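\documentclass[10pt]{amsart}
\usepackage{amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zt}{\mathbb{Z}_{(p)}/\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dR}{D_{\mathrm{dR}}}
\newcommand{\pst}{D_{\mathrm{pst}}}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
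\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Jumps of N\'eron models and exact covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the numerators of the jumps in Edixhoven's filtration, for an abelian variety or a torus $A$ over a $p$-adic field, with no restriction on the ramification. The jumps of $A$, together with the negatives of the jumps of the dual abelian variety, define a polynomial $P_A(t)$. We prove that $P_A(t)$ is the characteristic polynomial of tame monodromy times a quotient $Q(t^p)/Q(t)$, where $Q$ is a polynomial whose zeros are roots of unity. In particular, those of these numbers whose denominator is divisible by $p$ define residue classes that cover every $p$-adic unit the same number of times.

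We also prove a converse: every such exact cover is the multiset of jumps of a torus, and of an abelian variety. This determines all possible multisets of jumps of tori over $p$-adic fields, up to tame base change.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The jumps of a N\'eron model}
Let $K$ be a finite extension of $\Q_p$, and let $A$ be an abelian variety or a torus over $K$, of dimension $g$. Comparing the N\'eron model of $A$ with the N\'eron models over the tamely ramified extensions of $K$ gives Edixhoven's filtration of the special fiber \cite{Ed}. This filtration jumps at $g$ real numbers in $[0,1]$, counted with multiplicity. We regard them as a multiset $J(A)$ in $\R/\Z$.

If $A$ is tamely ramified, the jumps are exponents of the monodromy (\cite{HN1}, \cite{HN2}). In the wild case, the first general result is due to Halle \cite{Ha}. For a large class of Jacobians, he showed that the jumps are rational and depend only on the combinatorial type of a regular model of the curve. This was extended to all curves of index one in \cite{HN3} and \cite{EHN}. More recently, Overkamp and Vanni \cite{OV} proved that the jumps of tori, and of abelian varieties with potentially multiplicative reduction, are rational. They describe the general case as wide open.

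The paper \cite{Ha} ends with several questions. One of them asks what the numerators and denominators of the jumps mean, and another asks what happens for abelian varieties that are not Jacobians. We show that the numerators obey an exact law, valid for every $A$, and that for tori this law is the only constraint, up to tame base change.

\subsection{The characteristic polynomial}
Let $A^\vee$ be the dual abelian variety, and put $A^\vee=0$ if $A$ is a torus. Let $S(A)$ be the union of the multisets $J(A)$ and $-J(A^\vee)$. Writing $\e(x)=\exp(2\pi i x)$, we define
$$ P_A(t)=\prod_{s\in S(A)}(t-\e(s)). $$
Let $\ell\neq p$ be a prime, and let $P_A^{\mathrm{tame}}(t)\in\Z[t]$ be the characteristic polynomial of a generator of tame inertia on the part of $V_\ell A$ fixed by wild inertia. Our first main result, Theorem \ref{main}, says that
\begin{equation}\label{FE}
P_A(t)=P_A^{\mathrm{tame}}(t)\,\frac{Q(t^p)}{Q(t)}
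\end{equation}
for a unique monic polynomial $Q\in\mathbb{C}[t]$ whose zeros are roots of unity.

\subsection{Exact covers}
Equation \eqref{FE} shows that the jumps are rational, but most of its content concerns their numerators. An element $s\in\Q/\Z$ whose order is divisible by $p$ can be written as $c/p^k$, with $k\geq1$ and $c$ a unit in $\Z_{(p)}$. It defines the residue class
$$ B(s)=c+p^k\Z_p\subset\Z_p^\times. $$
We call a finite multiset of such elements an \emph{exact cover} if every $p$-adic unit lies in the same number of the classes $B(s)$. For $p=2$, the sets $\{1/2\}$, $\{1/4,3/4\}$ and $\{1/4,3/8,7/8\}$ are exact covers, and $\{1/4,3/8,5/8\}$ is not.

By Corollary \ref{cover}, the elements of $S(A)$ of order divisible by $p$ form an exact cover. Our second main result, Theorem \ref{converse}, is the converse. A multiset in $\Z[1/p]/\Z$ is the multiset of jumps of a torus over some $p$-adic field if and only if its nonzero elements form an exact cover. Each of these multisets also occurs for an abelian variety. A tame base change of degree $d$ multiplies the jumps by $d$ (\cite{OV}, Section 2.2), so this classifies the jumps of tori up to tame base change.

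\subsection{Twists and the cyclotomic tower}
The proof of \eqref{FE} uses no regular models. We twist the Tate module $T_pA$ by a tame character of exponent $a\in\Zt$, and measure the volume of its Galois cohomology by means of the Bloch--Kato exponential. In Section \ref{volumes} we show that this volume is governed by the average of the fractional parts $\fr{s+p^ka}$, where $s$ runs through $S(A)$ and $p^ka$ through the orbit of $a$.

We then pass to the $n$-th layer of the cyclotomic $\Z_p$-extension. In Section \ref{tower} we show that the volume at level $n$, minus $p^n$ times the volume at level $0$, does not depend on the Hodge filtration. By Artin induction, this difference can be computed from twists of $\Gm$. On the other hand, the variation of the volume at level $n$ with $a$ is bounded independently of $n$, because jumps lie in $[0,1]$. Letting $n$ tend to infinity, we obtain the averages for almost all $a$. A Fourier argument in Section \ref{equation} turns this into \eqref{FE}. The converse is proved in Section \ref{tori}, by computing the N\'eron models of explicit multinorm tori.

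\subsection{Related work}
Proposition \ref{independence} is a special case of the circle of results around Perrin-Riou's theorem $\delta(V)$, due for de Rham $(\varphi,\Gamma)$-modules to Nakamura \cite{Na} and to Ishida and Nakamura \cite{IN}. We include a proof of the form that we need. The use of Artin induction for invariants of N\'eron models of tori goes back to \cite{CY}, and $\Q_p$-valued characters were treated in this context by Chai and Kappen \cite{CK}. An untwisted comparison of $A$ with $A^\vee$, the equality of their base change conductors, is due to Overkamp and Suzuki \cite{OS}. Lemma \ref{livsic} is a version for step functions of Liv\v{s}ic's theorem on periodic orbits \cite{Liv}.

\section{Jumps and tame characters}

\subsection{Notation}
All local fields are finite extensions of $\Q_p$ inside $\Qb$, and $v$ is the valuation with $v(p)=1$. For such a field $F$ we write $\cO_F$, $\pi_F$, $k_F$, $G_F$ and $I_F$ for the ring of integers, a uniformizer, the residue field, the absolute Galois group and the inertia group. We put $f_F=[k_F:\mathbb{F}_p]$. The unramified extension of $K$ of degree $m$ is denoted by $K_m$.

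Throughout, $A$ is an abelian variety or a torus over $K$, and $\cA_F$ is its N\'eron model over $\cO_F$, which for a torus is only locally of finite type. We fix a finite Galois extension $L/K$ over which $A$ has semi-abelian reduction, or is split. Finite multisets in $\R/\Z$ are identified with their multiplicity functions, and $\fr{x}\in[0,1)$ is the fractional part of $x$.

\subsection{Jumps and Lie algebras}\label{jumps}
Let $F/K$ be finite, and let $F'=F(\pi_F^{1/d})$, where $p\nmid d$ and $\boldsymbol{\mu}_d\subset F$. By Edixhoven's theorem, $\Lie\cA_F$ is the module of $\boldsymbol{\mu}_d$-invariants in $\Lie\cA_{F'}$. Hence there are a basis $e_1,\ldots,e_g$ of $\Lie\cA_F$ and integers $0\leq n_1(d)\leq\ldots\leq n_g(d)<d$ such that
\begin{equation}\label{basis}
\Lie\cA_{F'}=\bigoplus_i\cO_{F'}\cdot\pi_F^{-n_i(d)/d}e_i.
\end{equation}
The $n_i(d)$ are the jumps of the filtration attached to $F'/F$ (\cite{HN1}, Theorem 10.4). The compatibility of these filtrations (\cite{Ha}, Lemma 2.3) gives $n_i(d)=\lfloor n_i(dd')/d'\rfloor$. The jumps of $A_F$ are the numbers $j_i=\sup_d n_i(d)/d$, and therefore
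\begin{equation}\label{approx}
n_i(d)/d\leq j_i\leq(n_i(d)+1)/d.
\end{equation}
None of these numbers changes under unramified extension of $F$.

\subsection{Tame characters}
Let $E\subset\Qb$ be a finite extension of $\Q_p$, with ring of integers $\cO$. It serves as a field of coefficients, and we enlarge it whenever this is convenient. A \emph{tame character} of $G_F$ is a character $\psi:G_F\to\cO^\times$ of finite order prime to $p$. Its \emph{exponent} is the element $a\in\Zt$ such that
$$ \psi(\sigma)=\pi_F^a/\sigma(\pi_F^a)\qquad\text{for all }\sigma\in I_F. $$
Restriction to an extension of ramification index $e$ multiplies the exponent by $e$. Every $a$ is the exponent of a tame character of $G_{K_m}$, for suitable $m$.

Multiplication by $p$ permutes $\Zt$, with finite orbits. For a function $\mu:\R/\Z\to\Q$ of finite support, and for $a\in\Zt$, we put
$$ \beta_\mu(a)=\frac1f\sum_{k=0}^{f-1}\sum_s\mu(s)\fr{s+p^ka}, $$
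where $f\geq1$ is any integer with $p^fa=a$.

\section{Volumes of Galois cohomology}\label{volumes}

\subsection{Generic lattices}
Let $U$ be a free $\cO$-module of finite rank with a continuous action of $G_{\Q_p}$. Put $V=U[1/p]$ and $D=\dR(V)$. Cohomology is that of $G_{\Q_p}$ unless a field is indicated.

\begin{dfn}
We call $U$ \emph{generic} if the following conditions hold.
\begin{enumerate}
\item[(G0)] $V$ is de Rham, $\Fil^{-1}D=D$ and $\Fil^1D=0$.
\item[(G1)] The reduction of $U$ modulo the maximal ideal of $\cO$ has $H^0=H^2=0$.
\item[(G2)] No nonzero vector of $\pst(V)$ is fixed by the inertia group of $\Q_p(\boldsymbol{\mu}_{p^\infty})$.
\end{enumerate}
\end{dfn}

These conditions pass to direct summands and to the Tate dual $U^*(1)$. If they hold, then $H^1(U)$ is free of the same rank as $U$, and $D_{\mathrm{cris}}$ vanishes for $V$ and for $V^*(1)$. The exponential and dual exponential maps of \cite{BK} and \cite{Ka} then form an exact sequence
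\begin{equation}\label{BKseq}
0\longrightarrow D/\Fil^0D\overset{\exp}{\longrightarrow}H^1(V)\overset{\exp^*}{\longrightarrow}\Fil^0D\longrightarrow0.
\end{equation}
It identifies $\det H^1(V)$ with $\det D$.

A \emph{gauge} is a valuation on the line $\det D\otimes_E\Qb$ that is compatible with $v$. Given a gauge, we let $\vol(U)$ be the valuation of a generator of $\det H^1(U)$.

\subsection{The cyclotomic tower}
Let $\mathbf{Q}_n/\Q_p$ be the layer of degree $p^n$ in the cyclotomic $\Z_p$-extension. Put $C_n=\Gal(\mathbf{Q}_n/\Q_p)$, $C=\varprojlim C_n$ and $\Lambda=\cO[[C]]$. Let $\Xi_n$ be the set of characters of $C_n$.

Let $U$ be generic, and let $\rho$ be an $\cO$-lattice with an action of $C_n$. Then $U\otimes\rho$ is generic, since $C_n$ is a $p$-group. Inside $B_{\mathrm{dR}}\otimes V\otimes\rho$ we have
$$ \Qb\otimes_{\Q_p}\dR(V\otimes\rho)=(\Qb\otimes_{\Q_p}D)\otimes_\cO\rho. $$
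Extending scalars along the multiplication map $\Qb\otimes_{\Q_p}E\to\Qb$, we see that a gauge for $U$ induces a gauge for $U\otimes\rho$. We define
$$ \delta_n(U)=\vol(U\otimes\cO[C_n])-p^n\vol(U). $$
This number does not depend on the gauge.

\begin{lemma}\label{formal}
Let $U$ be generic. Then $H^1(U\otimes\Lambda)$ is a free $\Lambda$-module, whose formation commutes with base change. We have
$$ \delta_n(U)=\sum_{\eta\in\Xi_n}\bigl(\vol(U\otimes\eta)-\vol(U)\bigr)\qquad\text{and}\qquad\delta_n(U^*(1))=-\delta_n(U). $$
\end{lemma}

\begin{proof}
The cohomology of $U\otimes\Lambda$ is computed by a perfect complex that commutes with base change. By (G1), its fiber at the closed point of $\Lambda$ has cohomology only in degree $1$. This proves the first assertion.

The inclusion $\cO[C_n]\subset\bigoplus_\eta\eta$ therefore changes the determinant of $H^1$ by the same factor as it changes the gauge. This gives the first formula. The second follows from Tate duality, under which the sequences \eqref{BKseq} for a representation and its Tate dual are dual to each other.
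\end{proof}

\subsection{Twists of the Tate module}
For a finite extension $F/K$ and a tame character $\psi$ of $G_F$, we put
$$ U(A,F,\psi)=\Ind_{G_F}^{G_{\Q_p}}(T_pA\otimes\psi). $$
Let $D_K$ be the de Rham module of $V_pA$ over $K$. We have $D_K/\Fil^0=\Lie A$ and $\Fil^0D_K=(\Lie A^\vee)^*$. We fix generators of $\det\Lie A$ and $\det\Lie A^\vee$.

Let $F'/F$ be the extension cut out by $\psi$, and extend each embedding $\sigma:F\to\Qb$ to $F'$. This identifies the de Rham module of $U(A,F,\psi)$, tensored with $\Qb$, with
$$ \bigoplus_{\sigma:F\to\Qb}D_K\otimes_{K,\sigma}\Qb. $$
Other extensions of the $\sigma$ change the identification by roots of unity. We thus obtain a gauge, and we always use this one.

Suppose that $F'/F$ is totally ramified of degree $d$. For $b\in\frac1d\Z/\Z$, let $x_i(b)$ be the least element of $b+\Z$ that is at least $-n_i(d)/d$, with $n_i(d)$ as in \eqref{basis}. We define $x_i^\vee(b)$ in the same way for $A^\vee$, and omit these terms if $A$ is a torus. We always have $|x_i(b)|<1$. By \eqref{approx},
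\begin{equation}\label{xformula}
x_i(b)=\fr{j_i+b}-j_i\qquad\text{if }j_i+b\neq0\text{ in }\R/\Z.
\end{equation}

\begin{lemma}\label{neron}
Let $\psi$ have exponent $a$. Assume that $F'/F$ is totally ramified, that $\psi$ is nontrivial on $I_{FL}$, and that $U(A,F,\psi)$ is generic. Then
$$ \vol U(A,F,\psi)=c_F+\sum_{k=0}^{f_F-1}\sum_i\bigl(x_i(p^ka)-x_i^\vee(-p^ka)\bigr)+r. $$
Here $c_F$ does not depend on $\psi$, and $|r|$ is bounded in terms of $A$, $I_F$ and $a$ only.
\end{lemma}

\begin{proof}
For a $\Z_p[\Gal(F'/F)]$-module $N$, put $N^\psi=(N\otimes_{\Z_p}\psi)^{\Gal(F'/F)}$. This is an exact functor. We apply it to groups of points after $p$-adic completion.

By Shapiro's lemma, $H^1(U(A,F,\psi))=H^1(F',T_pA)^\psi$. Kummer theory and Tate duality give an exact sequence
$$ 0\to A(F')^\psi\to H^1(F',T_pA)^\psi\to\Hom_\cO\bigl(A^\vee(F')^{\psi^{-1}},\cO\bigr)\to0. $$
For a torus, this uses that $H^1(F',A)$ is finite. The groups $A(F')^\psi$ and $A^\vee(F')^{\psi^{-1}}$ are torsion free, by (G1). The Bloch--Kato exponential is the exponential of the Lie group $A(F')$ followed by the Kummer map (\cite{BK}, Section 3), and $\exp^*$ is the transpose of $\exp$. So the volume is the valuation of the determinant of the lattice $\log A(F')^\psi$, minus that of $\log A^\vee(F')^{\psi^{-1}}$. It suffices to treat the first lattice.

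We compare $\log A(F')^\psi$ with $(\Lie\cA_{F'})^\psi$. Filter $A(F')$ by its congruence subgroups, and $\Lie\cA_{F'}$ by the powers of $\pi_{F'}$. The graded pieces of positive level are equivariantly isomorphic, and the logarithm identifies the steps of high level. It remains to compare the lengths of $\cA_{F'}(k_F)^\psi$ and $(\Lie\cA_{F'}\otimes k_F)^\psi$. The special fiber of $\cA_{F'}$ is built from three pieces, which by Lang's theorem we may consider separately.

The unipotent radical $H$ is killed by a power of $p$, so $\Z_p[\Gal(F'/F)]$ acts on it. For each idempotent $\varepsilon$ of this ring, $\varepsilon H$ is a smooth connected unipotent group with Lie algebra $\varepsilon\Lie H$. Hence $\varepsilon H(k_F)$ and $\varepsilon\Lie H$ have the same order, and $H$ contributes the same length to both sides.

The semi-abelian part has rational Tate module $(V_\ell A)^{I_{F'}}$. The group $I_{FL}$ acts on this space both unipotently and through a finite quotient, hence trivially. So it acts trivially on the semi-abelian part, which therefore contributes to neither side.

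The group of components is finitely generated. It is finite for an abelian variety, and for a torus $I_{FL}$ acts trivially on it modulo torsion. So the $\psi$-part of the geometric component group is finite. Its length bounds the remaining difference.

Finally we use \eqref{basis}. For $E$ large, $(\Lie\cA_{F'})^\psi$ is a sum of $f_F$ pieces, indexed by the embeddings $W(k_F)\to\cO$. They are free over $\cO_F\otimes_{W(k_F)}\cO$, and in a suitable order the $k$-th piece has the basis $\pi_F^{x_i(p^ka)}e_i$. Each embedding of $W(k_F)$ extends to $1/v(\pi_F)$ embeddings of $F$. So the factor $\pi_F^x$ contributes $x$ to the valuation of the determinant. The remaining contribution is that of $\Lie\cA_F$, and is independent of $\psi$.
\end{proof}

\begin{prop}\label{asymptotic}
There is a finite set $Z\subset\Zt$, depending on $A$, with the following property. Let $\psi$ and $\psi'$ be tame characters of some $G_{K_{m_0}}$, with exponents $a,a'\notin Z$. Then $U_m=U(A,K_m,\psi)$ and $U_m'=U(A,K_m,\psi')$ are generic for all multiples $m$ of $m_0$. For each $n$, and for $m$ sufficiently divisible, we have
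\begin{equation}\label{asym}
\delta_n(U_m)-\delta_n(U_m')=-p^nf_Km\bigl(\beta_{S(A)}(a)-\beta_{S(A)}(a')\bigr)+O(m)+O_n(1).
\end{equation}
The constant in $O(m)$ is independent of $n$ and $m$, and the one in $O_n(1)$ is independent of $m$.
\end{prop}

\begin{proof}
We choose $Z$ so that three conditions hold for $a\notin Z$. First, $A[p]\otimes\psi$ and its Tate dual have no inertia invariants. Second, $\psi$ is nontrivial on the inertia group of $L(\boldsymbol{\mu}_{p^\infty})$. Third, $s+p^ka\neq0$ for all $s\in S(A)$ and all $k$. Each condition excludes finitely many $a$. The first two give (G1) and (G2).

Write $K_m\otimes_{\Q_p}\mathbf{Q}_n$ as a product of fields $F$. Then $U_m\otimes\cO[C_n]$ is the sum of the $U(A,F,\psi)$. The gauges agree, as both are defined by the embeddings of $K_m\otimes\mathbf{Q}_n$ into $\Qb$. For $m$ sufficiently divisible, $\psi$ and $\psi'$ cut out totally ramified extensions of $K_m$ and of each $F$. So Lemma \ref{neron} applies. The inertia groups of these fields do not depend on $m$, and hence the terms $r$ add up to $O_n(1)$.

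Each $F$ has ramification index at least $p^n$, so $\sum_Ff_F\leq[K_m:\Q_p]$. Since $|x_i|<1$ and $|x_i^\vee|<1$, it follows that
$$ \vol(U_m\otimes\cO[C_n])-\vol(U_m'\otimes\cO[C_n])=O(m)+O_n(1). $$
For the field $K_m$ we use \eqref{xformula}, together with $-\fr{-x}=\fr{x}-1$ for $x\neq0$. This gives
$$ \vol(U_m)-\vol(U_m')=f_Km\bigl(\beta_{S(A)}(a)-\beta_{S(A)}(a')\bigr)+O(1), $$
and \eqref{asym} follows.
\end{proof}

\section{Independence of the Hodge filtration}\label{tower}

In this section $n$ is fixed. We show that $\delta_n(U)$ depends only on $\pst(V)$ without its filtration, and we determine how it changes when Frobenius is scaled.

\subsection{Families of $(\varphi,\Gamma)$-modules}
We use the following facts about $(\varphi,\Gamma)$-modules over the Robba ring with coefficients in an affinoid algebra (\cite{KPX}, Section 4.4, together with \cite{Liu} and \cite{Po}). Their cohomology is a perfect complex in degrees $[0,2]$, and commutes with base change. It satisfies Tate duality, its Euler characteristic is minus the rank, and for Galois representations it agrees with Galois cohomology. We write $\st$ for Fontaine's period, and $\chi$ for the cyclotomic character.

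Let $\sD$ be a $(\varphi,N,G_{\Q_p})$-module with coefficients in $E$. Give it the filtration with its only jump at $0$, and let $\Delta$ be the $(\varphi,\Gamma)$-module attached to it by Berger \cite{Be}. The functor $\sD\mapsto\Delta$ is exact. We have
\begin{equation}\label{modt}
\Delta/\st\Delta=\varinjlim_m\prod_{k\geq m}\Q_p(\boldsymbol{\mu}_{p^k})\otimes\dR(\Delta),
\end{equation}
with $\varphi$ acting as the shift. Thus $\varphi-1$ is surjective on $\Delta/\st\Delta$, with kernel $\Q_p(\boldsymbol{\mu}_{p^\infty})\otimes\dR(\Delta)$. It follows that $H^0(\Delta/\st\Delta)=\dR(\Delta)$, and that cup product with $\log\chi$ identifies this space with $H^1(\Delta/\st\Delta)$. The resulting map
$$ H^1(\Delta)\to H^1(\Delta/\st\Delta)=\dR(\Delta) $$
is the dual exponential $\exp^*$ (\cite{Na}, Section 2.4). Signs will play no role.

\subsection{The invariant $\delta_n(\sD)$}
Assume that $\sD$ satisfies (G2). Then $H^0$ vanishes for every twist of $\Delta$ by a continuous character of $\Q_p^\times$. Indeed, a nonzero class would give a submodule of $\Delta$ of rank one, and hence a line in $\sD$ on which inertia acts through $\Gal(\Q_p(\boldsymbol{\mu}_{p^\infty})/\Q_p)$. By duality, $H^2$ vanishes for all twists as well. In particular $H^2(\st\Delta)=0$. So $\exp^*$ is surjective, and it is an isomorphism by the Euler characteristic formula. The same holds for $\Delta\otimes\eta$, for all $\eta\in\Xi_n$.

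The continuous characters of $C$ form an open disc. Let $W$ be a closed subdisc containing $\Xi_n$, and let $\boldsymbol{\eta}$ be the universal character over $W$. By the above, $H^1(\Delta\otimes\boldsymbol{\eta})$ is a projective $\cO(W)$-module, whose formation commutes with base change. It is free, since $\cO(W)$ is a principal ideal domain. Choose a generator $b$ of its determinant, and a gauge for $\Delta$. For $\eta\in\Xi_n$, let $w(\eta)$ be the valuation of the image of $b(\eta)$ in $\det\dR(\Delta\otimes\eta)$ under $\exp^*$. We put
$$ \delta_n(\sD)=\sum_{\eta\in\Xi_n}\bigl(w(\eta)-w(1)\bigr). $$
A unit of $\cO(W)$ has constant valuation, so this is independent of all choices.

For $u\in E^\times$, let $\sD(u)$ be the module $\sD$ with $\varphi$ replaced by $u\varphi$.

\begin{lemma}\label{slope}
The invariant $\delta_n$ is additive in short exact sequences of modules satisfying {\rm(G2)}. Moreover, $\delta_n(\sD(u))$ is an affine function of $v(u)$.
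\end{lemma}

\begin{proof}
A short exact sequence gives a short exact sequence of the free modules $H^1(\Delta\otimes\boldsymbol{\eta})$, compatible with $\exp^*$. This proves additivity.

Let $u$ vary in a closed annulus $Y$. We obtain a family $\Delta(u)\otimes\boldsymbol{\eta}$ over $Y\times W$, whose $H^1$ is projective and commutes with base change. A line bundle on the product of an annulus and a disc is trivial (\cite{vdP}, Theorem 3.25). So, after enlarging $E$, we can choose a generator $b(u,\eta)$ of the determinant.

Rescaling the $k$-th factor in \eqref{modt} by $u^k$ identifies the family $\Delta(u)/\st\Delta(u)$ with the constant family $\Delta/\st\Delta$. Hence, for fixed $\eta\in\Xi_n$, the image of $b(u,\eta)$ under $\exp^*$ is an analytic function on $Y$, with values in the fixed line $\det\dR(\Delta\otimes\eta)$ and without zeros. The valuation of a unit on an annulus is an affine function of $v(u)$. The same is then true for $\delta_n(\sD(u))$.
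\end{proof}

\begin{prop}\label{independence}
If $U$ is generic and $V=U[1/p]$, then $\delta_n(U)=\delta_n(\pst(V))$.
\end{prop}

\begin{proof}
Let $M$ be the $(\varphi,\Gamma)$-module of $V$, and let $\Delta$ be the one attached above to $\pst(V)$. By (G0) and Berger's construction, we have $\st\Delta\subset M\subset\Delta$. The quotient $N=\Delta/M$ is given by \eqref{modt}, with $\dR(\Delta)=D$ replaced by $D/\Fil^0D$. Let $r$ be the dimension of this space. Consider the map
$$ \iota:H^1(M\otimes\boldsymbol{\eta})\to H^1(\Delta\otimes\boldsymbol{\eta}) $$
of free $\cO(W)$-modules of the same rank. After any base change, its kernel and cokernel are $H^0$ and $H^1$ of the corresponding twist of $N$.

If $\eta\in W$ has infinite order, then $H^0(N\otimes\eta)=0$, since every element of $\Q_p(\boldsymbol{\mu}_{p^\infty})$ has an open stabilizer. So $\det\iota$ does not vanish at $\eta$.

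If $\eta$ has finite order, put $D_\eta=\dR(V\otimes\eta)$. Identifying $H^1(\Delta\otimes\eta)$ with $D_\eta$, we can write the long exact sequence as
\begin{equation}\label{fourterm}
0\to D_\eta/\Fil^0\to H^1(V\otimes\eta)\overset{\iota(\eta)}{\longrightarrow}D_\eta\to D_\eta/\Fil^0\to0.
\end{equation}
The three maps are $\exp$, $\exp^*$ and the projection (\cite{Na}, Sections 2.3--2.5).

Let $\gamma$ be a topological generator of $C$, and put $\omega=\log\boldsymbol{\eta}(\gamma)/\log\chi(\gamma)\in\cO(W)$. The zeros of $\omega$ are the characters of finite order. At each of them $\omega$ is a local coordinate, and $\boldsymbol{\eta}\equiv\eta\cdot(1+\omega\log\chi)$ modulo $\omega^2$. The derivative of $\iota$ with respect to $\omega$ induces a map from $\ker\iota(\eta)$ to $\operatorname{coker}\iota(\eta)$. This is the connecting map $H^0(N\otimes\eta)\to H^1(N\otimes\eta)$ of the first order deformation, that is, cup product with $\log\chi$. In the coordinates of \eqref{fourterm}, it is the identity up to sign.

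Consequently $\omega^{-r}\det\iota$ is an isomorphism of determinant lines over all of $W$. Its value at $\eta\in\Xi_n$ is the isomorphism $\det H^1(V\otimes\eta)\cong\det D_\eta$ given by \eqref{BKseq}. By Lemma \ref{formal}, a generator of $\det H^1(U\otimes\Lambda)$ specializes to a generator of $\det H^1(U\otimes\eta)$ for every $\eta\in\Xi_n$. We take for $b$ its image under $\omega^{-r}\det\iota$. Then $w(\eta)=\vol(U\otimes\eta)$, and Lemma \ref{formal} gives the result.
\end{proof}

\section{The characteristic polynomial of the jumps}\label{equation}

\subsection{Averages over Frobenius orbits}
For a representation $\tau$ of $I_K$ with finite image, let $S^t(\tau)$ be the multiset of exponents of the tame characters that occur in $\tau$. This is additive in $\tau$. If $\tau$ is the semisimplification of $V_\ell A$, we write $S^t(A)$. Since the character of this representation is rational,
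$$ P_A^{\mathrm{tame}}(t)=\prod_{s\in S^t(A)}(t-\e(s)). $$

\begin{prop}\label{averages}
The function $\beta_{S(A)}-\beta_{S^t(A)}$ is constant outside a finite subset of $\Zt$.
\end{prop}

\begin{proof}
After an unramified extension of $K$, we may choose $L/K$ to be totally ramified. Put $G=\Gal(L/K)$. Let $\psi$ and $\psi'$ be tame characters of some $G_{K_{m_0}}$, with exponents $a$ and $a'$. We shall exclude finitely many values of $a$ and $a'$, independently of $n$ and $m$. In particular, we assume that both characters are nontrivial on the inertia group of $L(\boldsymbol{\mu}_{p^\infty})$.

Let $\sD$ be a $(\varphi,N,G)$-module. Restrict it to $K_m$, twist by $\psi$, and induce to $\Q_p$. The result satisfies (G2), so it has an invariant $\delta_n$. Let $\partial(\sD)$ be this invariant minus the one obtained from $\psi'$. For $\mu:\R/\Z\to\Q$ of finite support, we write $\sD\sim\mu$ if
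$$ \partial(\sD)=-p^nf_Km\bigl(\beta_\mu(a)-\beta_\mu(a')\bigr)+O(m)+O_n(1), $$
in the sense of Proposition \ref{asymptotic}. Let $\sD_A$ be the module of $V_pA\otimes E$. By Propositions \ref{asymptotic} and \ref{independence}, we have $\sD_A\sim S(A)$. We will show that also $\sD_A\sim S^t(A)$. Dividing by $p^nm$, and letting first $m$ and then $n$ tend to infinity, we obtain the proposition.

\smallskip
\emph{Step 1.} For a representation $\tau$ of $G$, put $\sD_\tau=\pst(\tau)$. The module of the Tate twist $\tau(1)$ is $\sD_\tau(p^{-1})$. We claim that
\begin{equation}\label{artin}
\sD_\tau\sim S^t(\tau)\qquad\text{and}\qquad\sD_\tau(p^{-1})\sim S^t(\tau)
\end{equation}
whenever the character of $\tau$ has values in $\Q_p$.

By Artin's theorem, $\tau$ is a rational combination of characters induced from $\Q_p$-valued characters of cyclic subgroups. An irreducible $\Q_p$-representation of a cyclic group is the tensor product of one of its $p$-part and one of its prime-to-$p$ part. The first factor is a virtual permutation representation. By additivity, we may therefore assume that $\tau=\Ind_H^G\vartheta$, where $\vartheta$ is the sum of a Galois orbit of tame characters of a subgroup $H$. The exponents of these characters form an orbit $O\subset\Zt$ under multiplication by $p$.

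Write $[G:H]=e=p^re'$, with $p\nmid e'$. The representation $\tau\otimes\psi$ is induced from a sum of tame characters with exponents $b+ea$, for $b\in O$. We apply Proposition \ref{asymptotic} to $\Gm$ over $L^H$, for which $S(\Gm)=\{0\}$. It gives a formula of the required shape for $\partial(\sD_\tau(p^{-1}))$, in which $\beta_\mu(a)$ is replaced by
$$ \sum_{b\in O}\beta_{\{0\}}(b+ea)=\beta_O(e'a). $$
Here we have used that $pO=O$. The same formula holds for $\partial(\sD_\tau)$, by the duality in Lemma \ref{formal} and the identity $-\fr{-x}=\fr{x}-1$.

By Frobenius reciprocity, $S^t(\tau)$ is the set of $y\in\Zt$ with $ey\in O$, or equivalently with $e'y\in O$. The distribution relation
$$ \sum_{e'y=b}\fr{y+x}=\fr{b+e'x}+\frac{e'-1}{2} $$
shows that $\beta_O(e'a)$ and $\beta_{S^t(\tau)}(a)$ differ by a constant. This proves \eqref{artin}.

\smallskip
\emph{Step 2.} For $E$ large, $N$ vanishes on every irreducible subquotient of $\sD_A$, and $\varphi^{f_K}$ acts on it as a scalar. These subquotients therefore have the form $\sD_{\tau_i}(u_i)$. Put $s_i=-v(u_i)$. By Lemma \ref{slope},
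$$ \partial(\sD_A)=\sum_i\Bigl((1-s_i)\,\partial(\sD_{\tau_i})+s_i\,\partial(\sD_{\tau_i}(p^{-1}))\Bigr). $$
For fixed $s$, the character of $\bigoplus_{s_i=s}\tau_i$ is the trace of $G$ on the part of slope $-s$ in the isocrystal of $V_pA$ over $L$. As $G$ commutes with $\varphi$, this trace lies in $\Q_p$. So \eqref{artin} applies to each of these sums, and we get $\sD_A\sim S^t(\bigoplus_i\tau_i)$.

It remains to note that $\bigoplus_i\tau_i$ has the same character as $V_\ell A$ on $I_K$. This is clear for a torus. For an abelian variety, both characters are computed from the action of $G$ on the toric and abelian parts of the special fiber of $\cA_L$; see \cite{CI} for the $p$-adic side.
\end{proof}

\subsection{Periodic orbits}
The next lemma recovers a multiset from its averages, as far as this is possible.

\begin{lemma}\label{livsic}
Let $\mu:\R/\Z\to\Z$ have finite support, and assume that $\beta_\mu$ is constant outside a finite set. Then there is a function $I:\R/\Z\to\Z$ of finite support such that $\mu(x)=I(px)-I(x)$ for all $x$.
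\end{lemma}

\begin{proof}
Put $\phi(x)=\sum_s\mu(s)\fr{s+x}$. For $r\geq1$, $N=p^r-1$ and $h\in\Z$, let
$$ \phi_r(h)=\frac1N\sum_{a\in\frac1N\Z/\Z}\phi(a)\,\e(-ha). $$
Fix an integer $h$ prime to $p$. For $a\in\frac1N\Z/\Z$ we have $\sum_{k<r}\phi(p^{r-k}a)=r\beta_\mu(a)$. Multiplying by $\e(-ha)$ and averaging over $a$, we obtain
\begin{equation}\label{finite}
\sum_{k=0}^{r-1}\phi_r(hp^k)=O(r/N)\qquad\text{as }r\to\infty.
\end{equation}
For $0\leq k<r$, the distance from $hp^{k-r}$ to $\Z$ is at least $p^{k-r}$. If $N\geq2|h|$, the distance from $hp^k/N$ to $\Z$ is then at least $p^{k-r}/2$. Since $\phi$ has bounded variation, summation by parts gives $\phi_r(hp^k)=O(p^{-k})$, uniformly in $r$. For fixed $k$, the Riemann sum $\phi_r(hp^k)$ converges to
$$ \int_0^1\phi(x)\,\e(-hp^kx)\,dx=\frac{-1}{2\pi ihp^k}\sum_s\mu(s)\,\e(hp^ks). $$
Dominated convergence in \eqref{finite} now gives
$$ \sum_{k\geq0}p^{-k}\sum_s\mu(s)\,\e(hp^ks)=0\qquad\text{for all }h\text{ prime to }p. $$

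Consider the summable function $\nu(x)=\sum_{k\geq0}p^{-k}\sum_{p^ks=x}\mu(s)$ as a measure on $\R/\Z$. We have shown that its Fourier coefficients vanish outside $p\Z$. So $\nu$ is invariant under translation by $1/p$, and there is a summable function $I$ with $I(px)=\nu(x)$. The definition of $\nu$ gives
$$ \nu(x)=\mu(x)+\frac1p\sum_{py=x}\nu(y)=\mu(x)+I(x), $$
which is the required identity.

In particular, $I(px)\equiv I(x)$ modulo $\Z$. So $I$ is congruent to $I(y)$ at all $p^k$ solutions of $p^kx=y$. As $I$ is summable, this forces $I(y)\in\Z$. A summable function with integer values has finite support.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $A$ be an abelian variety or a torus over a finite extension of $\Q_p$. There is a unique monic polynomial $Q\in\mathbb{C}[t]$ whose zeros are roots of unity, and which satisfies
$$ P_A(t)\,Q(t)=P_A^{\mathrm{tame}}(t)\,Q(t^p). $$
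\end{thm}

\begin{proof}
Write $S=S(A)$ and $S^t=S^t(A)$. By Proposition \ref{averages} and Lemma \ref{livsic},
\begin{equation}\label{coboundary}
S(x)-S^t(x)=I(px)-I(x)
\end{equation}
for a function $I:\R/\Z\to\Z$ of finite support. Recall that $S^t$ is supported on $\Zt$, which is the set of periodic points for multiplication by $p$.

Given $y_0\in\R/\Z$, choose $y_1,y_2,\ldots$ outside $\Zt$ with $py_{k+1}=y_k$. These points are distinct, so \eqref{coboundary} gives
\begin{equation}\label{Iformula}
I(y_0)=\sum_{k\geq1}S(y_k).
\end{equation}
Hence $I$ is nonnegative and uniquely determined. If $y$ is irrational, the points $p^ky$ are distinct, and $I(p^ky)$ is nondecreasing in $k$ by \eqref{coboundary}. So $I(y)=0$. The polynomial $Q(t)=\prod_y(t-\e(y))^{I(y)}$ therefore has the required properties.
\end{proof}

\begin{cor}\label{cover}
All elements of $S(A)$ are rational. Let $S^w(A)$ consist of those whose order is divisible by $p$. Then the following statements hold.
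\begin{enumerate}
\item The number of elements of $S^w(A)$ is the codimension of the wild inertia invariants in $V_\ell A$. It is also equal to $(p-1)\deg Q$.
\item The multiset $S^w(A)$ is an exact cover. It covers each unit as many times as $Q$ has zeros of order prime to $p$, counted with multiplicity.
\item If $p^k$ divides the order of an element of $S(A)$, then $k\leq\deg Q$.
\end{enumerate}
\end{cor}

\begin{proof}
The zeros of $P_A$ are roots of unity, by the theorem. Multiplication by $p$ permutes $\Zt$. Summing \eqref{coboundary} over this set, we see that $S(A)$ and $S^t(A)$ have equally many elements in it. Comparing degrees gives (1).

Let $\bar S$ and $\bar I$ be the direct images of $S(A)$ and $I$ under $\Q/\Z\to\Q_p/\Z_p$. For $x\neq0$ we have $\bar S(x)=\bar I(px)-\bar I(x)$. The number of $s\in S^w(A)$ for which $B(s)$ contains a given unit $z$ is
$$ \sum_{k\geq1}\bar S(z/p^k)=\bar I(0). $$
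This proves (2).

Finally, let $s\in S(A)$ have order divisible by $p^k$. The points $ps,\ldots,p^ks$ are distinct, and $I$ is positive at each of them by \eqref{Iformula}. This proves (3).
\end{proof}

\section{Tori with prescribed jumps}\label{tori}

\subsection{Trees}
The \emph{children} of $w\in\Z[1/p]\cap[0,1)$ are the numbers $(w+k)/p$, for $0\leq k<p$. The \emph{depth} $r(w)$ is the exponent of $p$ in the denominator of $w$. A \emph{tree} is a finite subset $\cN\subset\Z[1/p]\cap[0,1)$ that contains $0$ and is stable under $w\mapsto\fr{pw}$. Its \emph{leaves} are the children of elements of $\cN$ that do not belong to $\cN$. There are $(p-1)|\cN|$ of them.

For $w\neq0$, the class $B(w)$ is the disjoint union of the classes of the children of $w$. So the sets of leaves of trees are exactly the partitions of $\Z_p^\times$ into residue classes. Two residue classes are nested or disjoint. Hence the maximal classes in a nonempty exact cover, each taken once, form a partition. By induction, every exact cover in $\Z[1/p]/\Z$ is a union of sets of leaves.

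\subsection{Construction}
Fix a tree $\cN$. For its nonzero elements $w$, we choose positive integers $n_w$ such that
\begin{enumerate}
\item[(a)] $w+n_w(p^{-1}+\ldots+p^{-r(w)})\in\Z$;
\item[(b)] $n_w\geq p^{r(w)+1}n_z$ whenever $z\in\cN$ is a proper descendant of $w$.
\end{enumerate}
Condition (a) prescribes $n_w$ as a unit modulo $p^{r(w)}$. So we can choose the $n_w$ in order of decreasing depth.

Let $K$ be a $p$-adic field whose absolute ramification index is at least $2n_w$ for all $w$. Let $\pi$ be a uniformizer, and let $\ord$ be the valuation with $\ord\pi=1$. Writing $n_w=pq+i$ with $0<i<p$, we define totally ramified extensions of degree $p$ by
$$ M_0=K[\theta]/(\theta^p-\pi),\qquad M_w=K[\theta]/(\theta^p-\pi^{q+1}\theta^i-\pi). $$
Let $N_w$ be the norm from $M_w$ to $K$, and put
$$ T=\Bigl\{(y_w)\in\prod_{w\in\cN}\Res_{M_w/K}\Gm\ :\ N_w(y_w)=N_0(y_0)\text{ for all }w\Bigr\}\Big/\Gm, $$
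where $\Gm$ is embedded diagonally. This is a torus of dimension $(p-1)|\cN|$. It is isogenous to $\prod_w(\Res_{M_w/K}\Gm)/\Gm$, and so it is anisotropic over every tamely ramified extension of $K$. We will show that its jumps are the leaves of $\cN$.

\subsection{The norm equations}
We identify all the $M_w$ with $M_0$ as vector spaces, using the basis $1,\theta,\ldots,\theta^{p-1}$. For $\xi=\sum_k\xi_k\theta^k$ with $\xi_k\in\Qb$, we put
$$ \ord\xi=\min_k(\ord\xi_k+k/p),\qquad\sF(\xi)=\sum_k\pi^k\xi_k^p, $$
and we let $\lambda(\xi)$ be the coefficient of $\theta^0$. Products $\theta^m\xi$ are always taken in $M_0\otimes\Qb$. We have $\sF(\theta^m\xi)=\pi^m\sF(\xi)$, and $\sF$ is $\Z$-linear up to terms divisible by $p$. Moreover $\ord\sF(\xi)\geq p\ord\xi$, with equality if the $\xi_k$ lie in a tamely ramified extension of $K$. In this section, $O(c)$ denotes a term of order at least $c$.

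Fix $w\neq0$, and put $n=n_w$, $\alpha=\pi^{q+1}$ and $\kappa=n/p$. The norm $N_w$ is a polynomial over $\Z$ in $\pi$, $\alpha$ and the coordinates. For $\alpha=0$ it becomes $N_0$, which is congruent to $\sF$ modulo $p$. By weighted homogeneity, a term of $N_w(1+\zeta)$ of degree $j$ in $\alpha$ and degree $l$ in $\zeta$ is $O(j\kappa+l\ord\zeta)$. By Newton's identities, the term with $j=l=1$ is $(p-i)\alpha\zeta_{p-i}=(p-i)\lambda(\theta^n\zeta)$. For $\ord\zeta>0$ we therefore have
\begin{equation}\label{norm1}
N_w(1+\zeta)=1+\sF(\zeta)-i\lambda(\theta^n\zeta)+O\bigl(\min(\kappa+2\ord\zeta,\,2\kappa)\bigr).
\end{equation}

Let $y_0=1+u$, with $\lambda(u)=0$ and $\ord u>0$. Write the term of $N_w(y_0)/N_0(y_0)$ that is linear in $\alpha$ as $-i\alpha h_{p-i}(u)$. This defines a function $h_{p-i}$ for each $0<i<p$, which does not depend on $q$. We put $\xi^{(0)}=\sum_{k=1}^{p-1}h_k(u)\theta^k$. The map $u\mapsto\xi^{(0)}$ sends the open polydisc $\{\lambda(u)=0,\ \ord u>0\}$ to itself and fixes the origin. Its derivative there is diagonal and congruent to the identity modulo $p$. So it is an automorphism, and we may use $\xi^{(0)}$ as a coordinate. We have
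\begin{equation}\label{norm2}
N_w(y_0)/N_0(y_0)=1-i\lambda(\theta^n\xi^{(0)})+O(2\kappa).
\end{equation}

Now write $y_w=y_0(1+\zeta_w)$, with the product taken in $M_w$. The torus $T$ is defined by the vanishing of the functions $\Phi_w=N_w(y_w)/N_0(y_0)-1$. If $\ord\zeta_w\geq\kappa/p$, then \eqref{norm1} and \eqref{norm2} give
\begin{equation}\label{Phi1}
\Phi_w=\sF(\zeta_w)-i\lambda\bigl(\theta^n(\xi^{(0)}+\zeta_w)\bigr)+O(\kappa+2\kappa/p).
\end{equation}

\subsection{Changing coordinates}
Let $0=w_0,w_1,\ldots,w_r=w$ be the path from $0$ to $w$, so that $r=r(w)$ and $w_l=(w_{l-1}+k_l)/p$. Put
$$ \sigma_l=n(p^{-1}+\ldots+p^{-l}),\qquad m_l=w_l+\sigma_l. $$
Then $pm_l=m_{l-1}+k_l+n$. By (a), it follows that $m_r,\ldots,m_0$ are integers. Note also that
\begin{equation}\label{sigma}
\kappa=\sigma_1\leq\sigma_r<\sigma_{r+1}<n/(p-1)\leq\kappa+2\kappa/p.
\end{equation}
We define new coordinates $\xi^{(w)}$, by induction on the depth, through the linear relations
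$$ \zeta_w=\sum_{l=1}^ri^l\theta^{m_l}\xi^{(w_l)}. $$
We index their components by children, writing $\xi^{(z)}=\sum_kx_{(z+k)/p}\,\theta^k$ for $z\in\cN$. Here $x_0=0$. With this notation,
$$ \lambda(\theta^{n+m_{l-1}}\xi^{(w_{l-1})})=\pi^{m_l}x_{w_l}. $$
Put $E_z=\sF(\xi^{(z)})-x_z$. If all terms in the sum defining $\zeta_w$ have order at least $\kappa/p$, then \eqref{Phi1} becomes
\begin{equation}\label{Phi2}
\Phi_w=\sum_{l=1}^ri^l\pi^{m_l}E_{w_l}-i^{r+1}\lambda(\theta^{n+m_r}\xi^{(w)})+O(\sigma_{r+1}).
\end{equation}

Let $\Omega$ be the open polydisc given by $\ord x_c>-c$, where $c$ runs through the leaves and the nonzero elements of $\cN$. Equivalently, $\ord\xi^{(z)}>-z/p$ for all $z\in\cN$. The equations $\Phi_w=0$ cut out in $\Omega$ an open neighborhood $\mathbb{D}$ of the origin of the analytic group $T$.

\begin{lemma}\label{polydisc}
The coordinates $x_c$ indexed by the leaves identify $\mathbb{D}$ with the open polydisc $\{\ord x_c>-c\}$.
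\end{lemma}

\begin{proof}
On $\Omega$ we have $\ord(\theta^{m_l}\xi^{(w_l)})>\sigma_l/p$. So \eqref{Phi2} holds, and its middle term has order greater than $\kappa+\sigma_r/p=\sigma_{r+1}$. We replace the $\Phi_w$ by the equivalent system
$$ \Psi_w=i^{-r}\pi^{-m_r}\Bigl(\Phi_w-\sum_{l=1}^{r-1}i^l\pi^{m_l}\Psi_{w_l}\Bigr). $$
Put $\epsilon_w=n_w/p^{r(w)+1}>0$. We claim that
\begin{equation}\label{Psi}
\Psi_w=E_w+O(\epsilon_w-w)\qquad\text{on }\Omega.
\end{equation}
Assume this for $w_1,\ldots,w_{r-1}$. Then $\pi^{m_l}(E_{w_l}-\Psi_{w_l})=O(\sigma_l+\epsilon_{w_l})$ for $l<r$. By (b) and \eqref{sigma}, we have $\epsilon_{w_l}\geq n>\sigma_{r+1}$. So $\Psi_w=E_w+O(\sigma_{r+1}-m_r)$, which is \eqref{Psi}.

Consider the map that keeps the coordinates indexed by the leaves, and replaces each $x_w$ by $-\Psi_w$. By \eqref{Psi}, it sends $\Omega$ to itself, and it fixes the origin. As $\sF$ has no linear terms, its derivative at the origin differs from the identity by a strict contraction of $\Omega$. Hence it is an automorphism of $\Omega$, and the lemma follows.
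\end{proof}

\begin{lemma}\label{points}
Let $F/K$ be finite and tamely ramified. Then $\mathbb{D}(F)$ is a subgroup of $T(F)$ of index at most $p$.
\end{lemma}

\begin{proof}
By Hilbert's Theorem 90, every point of $T(F)$ is represented by a tuple $(y_w)$ over $F$. We show that $\mathbb{D}(F)$ is the subgroup defined by $\ord y_0\in\ord F^\times$. It is clearly contained in this subgroup. Conversely, a point of the subgroup can be scaled so that $y_0=1+u$, with $\lambda(u)=0$ and $\ord u>0$. We prove that $\ord\xi^{(w)}>-w/p$ by induction on the depth, the case $w=0$ being clear.

By \eqref{norm2}, we have $N_w(1+\zeta_w)=1+O(\kappa)$. Since $M_w\otimes F$ is a totally ramified extension of $F$ of degree $p$, this implies $\ord\zeta_w>0$. Then \eqref{norm1} gives $\sF(\zeta_w)=O(\kappa)$, and so $\ord\zeta_w\geq\kappa/p$. Together with the induction hypothesis, this shows that \eqref{Phi2} holds at our point. Moreover, \eqref{Psi} holds for $w_1,\ldots,w_{r-1}$, because it only involves the coordinates $\xi^{(w_l)}$ with $l<r$. We obtain
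$$ \sF(\theta^{m_r}\xi^{(w)})=\pi^{m_r}x_w+i\lambda(\theta^{n+m_r}\xi^{(w)})+O(\sigma_{r+1}). $$

Put $z=\ord(\theta^{m_r}\xi^{(w)})$, and suppose that $pz\leq\sigma_r$. The left side has order $pz$. The first term on the right has order greater than $\sigma_r$, since $x_w$ is a component of $\xi^{(w_{r-1})}$. The second has order at least $\kappa+z$, which exceeds $pz$ by \eqref{sigma}. This is a contradiction. Hence $z>\sigma_r/p$, as required.
\end{proof}

\subsection{The N\'eron models}

\begin{prop}\label{leaves}
The jumps of $T$ are the leaves of $\cN$.
\end{prop}

\begin{proof}
Let $d$ be prime to $p$, let $K'=K(\pi^{1/d})$, and let $\mathcal{T}$ be the N\'eron model of $T$ over $\cO_{K'}$. The torus stays anisotropic over all unramified extensions of $K'$. So $\mathcal{T}$ is affine and of finite type, and the identity component of its special fiber is unipotent.

Let $\mathbb{D}_d\subset\mathbb{D}$ be the closed polydisc over $K'$ given by $\ord x_c\geq-\lfloor dc\rfloor/d$ for all leaves $c$. Since $dc\notin\Z$, we have $\mathbb{D}_d(F)=\mathbb{D}(F)$ for every unramified extension $F/K'$. A regular function on $\mathcal{T}$ is integral at all these points, and hence has supremum norm at most $1$ on $\mathbb{D}_d$. So the inclusion of $\mathbb{D}_d$ into $T$ extends to a morphism from formal affine space over $\cO_{K'}$ to the completion of $\mathcal{T}$.

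The Jacobian determinant of this morphism has no zeros on $\mathbb{D}_d$. It is therefore a unit times a constant $\gamma\in\cO_{K'}$. Measure $T(F)$ with a generator of the invariant volume forms on $\mathcal{T}$. Then $\mathbb{D}_d(F)$ has measure $|\gamma|_F$, the normalized absolute value of $\gamma$. The group $T(F)$ has measure $|\mathcal{T}(k_F)|\cdot|k_F|^{-\dim T}\geq1$. By Lemma \ref{points}, we get $|\gamma|_F\geq1/p$ for all unramified $F/K'$. Hence $\gamma$ is a unit.

It follows that $\Lie\mathcal{T}$ has the basis $\pi^{-\lfloor dc\rfloor/d}\,\partial/\partial x_c$. Comparing this with the case $d=1$, we see that the integers $n_i(d)$ of Section \ref{jumps} are the $\lfloor dc\rfloor$. So the jumps are the leaves $c$.
\end{proof}

\begin{thm}\label{converse}
For a finite multiset $J$ in $\Z[1/p]/\Z$, the following are equivalent.
\begin{enumerate}
\item $J=J(T)$ for a torus $T$ over a finite extension of $\Q_p$.
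\item The nonzero elements of $J$ form an exact cover.
\end{enumerate}
If these conditions hold, then every $p$-adic field of sufficiently large absolute ramification index carries both a torus and an abelian variety whose multiset of jumps is $J$.
\end{thm}

\begin{proof}
For a torus we have $S(T)=J(T)$, so (1) implies (2) by Corollary \ref{cover}. Conversely, write the nonzero part of $J$ as a union of sets of leaves. Let $T$ be the product of the corresponding tori from Proposition \ref{leaves}, and of one copy of $\Gm$ for each zero in $J$. Then $J(T)=J$.

Let $A$ be the tensor product of a Tate curve over $K$ with the cocharacter lattice of $T$. This is an abelian variety, uniformized by $T$. Over every finite extension of $K$, the formal N\'eron models of $A$ and $T$ have the same identity component (\cite{BX}, Theorem 2.3). Hence $J(A)=J(T)$.
\end{proof}

\section{Examples and computations}

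\subsection{Elliptic curves}
For a wildly ramified elliptic curve we have $P_A^{\mathrm{tame}}=1$. Its jump depends only on the Kodaira type (\cite{Ed}; see also \cite{Ha}, Table 1). Table \ref{table} gives the polynomial $Q$ in each case.

\begin{table}[htb]\caption{Wildly ramified elliptic curves}\label{table}
\begin{tabular}{|c|c|c|c|c|}
\hline
Type & Jump & $P_A$ & $p$ & $Q$\\
\hline
$I_n^*$, $n\geq0$ & $1/2$ & $(t+1)^2$ & $2$ & $(t-1)^2$\\
$II$, $II^*$ & $1/6$, $5/6$ & $t^2-t+1$ & $2$ & $t^2+t+1$\\
$III$, $III^*$ & $1/4$, $3/4$ & $t^2+1$ & $2$ & $t^2-1$\\
$II$, $II^*$ & $1/6$, $5/6$ & $t^2-t+1$ & $3$ & $t+1$\\
$IV$, $IV^*$ & $1/3$, $2/3$ & $t^2+t+1$ & $3$ & $t-1$\\
\hline
\end{tabular}
\end{table}

\subsection{Higher dimension}
In Table \ref{table}, the polynomials have integer coefficients. This fails in general.

\begin{ex}
Let $p=2$ and $\cN=\{0,1/2,3/4\}$. We may take $n_{3/4}=3$ and $n_{1/2}=13$. The three quadratic fields are then given by
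$$ \theta^2=\pi,\qquad\theta^2=\pi^7\theta+\pi,\qquad\theta^2=\pi^2\theta+\pi, $$
over a field $K$ of absolute ramification index at least $26$. The resulting torus has dimension $3$, and its jumps are $1/4$, $3/8$ and $7/8$. The zeros of $Q$ are $1$, $-1$ and $\e(3/4)$.

Adding $7/8$ to the tree gives an abelian variety of dimension $4$ with jumps $1/4$, $3/8$, $7/16$ and $15/16$. The numbers $\e(\pm j)$ then include only four of the eight primitive $16$-th roots of unity. So they are not the eigenvalues of any matrix over $\Q$, in contrast with the tame case.
\end{ex}

\begin{ex}
For any $p$, the tree $\{0,1/p,\ldots,1/p^{k-1}\}$ gives a torus of dimension $(p-1)k$ with the jump $1/p^k$. So the bound in Corollary \ref{cover}(3) is attained.
\end{ex}

\subsection{Final remarks}
The proof of Theorem \ref{main} uses Galois cohomology and $p$-adic Hodge theory over a finite extension of $\Q_p$. The statement makes sense over any complete discretely valued field with perfect residue field, but we have not proved it in that generality.

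For abelian varieties our description is not complete. Theorem \ref{main} constrains the union of $J(A)$ and $-J(A^\vee)$, and Theorem \ref{converse} realizes every exact cover in $\Z[1/p]/\Z$ as $J(A)$. We do not know in which ways a multiset satisfying \eqref{FE} can be divided between $A$ and its dual. It would also be interesting to find a natural space on which $Q$ is a characteristic polynomial.

\begin{thebibliography}{99}

\bibitem{Be} L.~Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008), 13--38.

\bibitem{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem{BX} S.~Bosch and X.~Xarles, \emph{Component groups of N\'eron models via rigid uniformization}, Math. Ann. 306 (1996), 459--486.

\bibitem{CK} C.-L.~Chai and C.~Kappen, \emph{A refinement of the Artin conductor and the base change conductor}, arXiv:1303.0423.

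\bibitem{CY} C.-L.~Chai and J.-K.~Yu, \emph{Congruences of N\'eron models for tori and the Artin conductor}, with an appendix by E.~de Shalit, Ann. of Math. 154 (2001), 347--382.

\bibitem{CI} R.~Coleman and A.~Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. 97 (1999), 171--215.

\bibitem{Ed} B.~Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. 81 (1992), 291--306.

\bibitem{EHN} D.~Eriksson, L.~H.~Halle and J.~Nicaise, \emph{A logarithmic interpretation of Edixhoven's jumps for Jacobians}, Adv. Math. 279 (2015), 532--574.

\bibitem{Ha} L.~H.~Halle, \emph{Galois actions on models of curves}, arXiv preprint, November 2007.

\bibitem{HN1} L.~H.~Halle and J.~Nicaise, \emph{Motivic zeta functions of abelian varieties, and the monodromy conjecture}, Adv. Math. 227 (2011), 610--653.

\bibitem{HN2} L.~H.~Halle and J.~Nicaise, \emph{Jumps and monodromy of abelian varieties}, Doc. Math. 16 (2011), 937--968.

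\bibitem{HN3} L.~H.~Halle and J.~Nicaise, \emph{N\'eron models and base change}, Lecture Notes in Math. 2156, Springer, 2016.

\bibitem{IN} T.~Ishida and K.~Nakamura, \emph{Local $\varepsilon$-conjecture and $p$-adic differential equations}, arXiv:2302.09744.

\bibitem{Ka} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\mathrm{dR}}$}, Lecture Notes in Math. 1553, Springer, 1993, 50--163.

\bibitem{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014), 1043--1115.

\bibitem{Liu} R.~Liu, \emph{Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not. (2008).

\bibitem{Liv} A.~N.~Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972), 1278--1301.

\bibitem{Na} K.~Nakamura, \emph{Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring}, J. Inst. Math. Jussieu 13 (2014), 65--118.

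\bibitem{OS} O.~Overkamp and T.~Suzuki, \emph{Chai's conjectures on base change conductors}, arXiv:2310.01289.

\bibitem{OV} O.~Overkamp and I.~Vanni, \emph{Unirational algebraic groups and tame ramification}, arXiv:2604.18436.

\bibitem{Po} J.~Pottharst, \emph{Analytic families of finite-slope Selmer groups}, Algebra Number Theory 7 (2013), 1571--1612.

\bibitem{vdP} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compositio Math. 45 (1982), 165--198.

\end{thebibliography}

\end{document}
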